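# Optimal scaling of the success probability of integrated quantum photonic circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Photonic entangling gates are probabilistic, so on a chip without feed-forward the success probability of a circuit decays exponentially with its gate count. Zhang *et al.* proposed to design the whole circuit as one post-selected operator, and trained two-qubit examples. Here, we determine how this approach scales. We give an explicit static circuit that implements any $n$-qubit unitary exactly, using single-photon ancillas, with heralded success probability $2^{-O(n\log n)}$. Gate-by-gate synthesis of a generic unitary gives only $2^{-\Omega(4^n)}$. We prove that the order $n\log n$ is optimal for almost all unitaries, for any number of ancillas and even at fidelity $1/2$. Our ancilla count is asymptotically within a factor of two of the minimum. As a consequence, large brickwork circuits can be run with an effective success probability per gate arbitrarily close to one. The optimality proof also establishes a conjecture of Berkowitz and Devlin on permanents.

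***Introduction*** - Programmable photonic chips can apply any linear transformation to a set of waveguide modes [1]. Together with single photons and detectors, they can also perform entangling logic. The gates become nearly deterministic if later operations depend on earlier measurements [2], but this requires fast switching and delays. A static chip must instead post-select.

Much work has gone into raising the success probability of individual gates. The best known heralded CNOT with single-photon ancillas and no feed-forward succeeds with probability $2/27$ [3,4]. In the coincidence basis, one ancilla photon gives $0.1524$ [5,6], or $1/4$ if outcome-dependent corrections are allowed [7,8]. These probabilities multiply along a circuit. Almost every $n$-qubit unitary needs at least $(4^n-3n-1)/4$ CNOT gates [9], so gate-by-gate synthesis succeeds with doubly exponentially small probability.

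Zhang *et al.* [5] addressed this decay by training a single transfer matrix for the entire circuit. Earlier numerical work found that such single-shot designs outperform decompositions for generic two-qubit gates and the Toffoli gate [4], and explored gates between photons that each carry several qubits [10]. For states, photon catalysis is known to be universal [11]. These works do not determine the success probability attainable for general $n$. To our knowledge, the best general guarantee has remained doubly exponentially small.

Here, we show that the optimum is $2^{-\Theta(n\log n)}$. We first construct a gate that joins two photonic qudits into one photon, at a cost polynomial in their dimension. We apply it to (i) arbitrary $n$-qubit unitaries, for which we also prove a matching upper bound, and (ii) deep brickwork circuits and stochastic simulation. All results are analytical and assume ideal components.

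***Framework and Architecture*** - We use the model of Ref. [5]. There are $n$ dual-rail qubits in $2n$ signal modes, and $k$ ancilla photons in $k$ further modes. They enter a fixed interferometer together with any number of vacuum modes. A run is accepted if each of $k$ designated detectors receives one photon and each output qubit contains one photon.

The relevant block $W$ of the interferometer is a $(2n+k)\times(2n+k)$ matrix with $\|W\|\le1$, and every such contraction is realizable. The logical operator is

$$\bar U_{yx}=\operatorname{per}W[y,x],\qquad x,y\in\{0,1\}^n, \tag{1}$$

where $W[y,x]$ keeps the rows occupied in $y$, the columns occupied in $x$, and all ancilla rows and columns. The mean success probability and the fidelity to a target $U$ are

$$p=2^{-n}\|\bar U\|_F^2,\qquad F=\frac{|\operatorname{Tr}U^\dagger\bar U|^2}{2^n\|\bar U\|_F^2}, \tag{2}$$

where $\|\cdot\|_F$ is the Frobenius norm. A circuit is *heralded* if the detection pattern on the non-signal modes already guarantees a valid dual-rail output. Heralded circuits can be cascaded. Since no element depends on a measurement result, a cascade is again a single matrix $W$.

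***A qudit joining gate*** - Joining transfers the states of two photons to one photon. It was introduced for two qubits by Vitelli *et al.* and Passaro *et al.*, who built it from CNOT gates [12]. We need a version whose cost grows slowly with the dimension.

**Lemma 1.** *Let $d,d'\ge2$ and $D=dd'$. Let one photon occupy modes $a_1,\dots,a_d$ and another occupy modes $b_1,\dots,b_{d'}$. A circuit with $D$ ancilla photons, heralded by $D+1$ detected photons, performs*

$$|a_ib_j\rangle\mapsto\alpha_D|c_{ij}\rangle,\qquad \alpha_D>\frac1{190D^2}, \tag{3}$$

*where $|c_{ij}\rangle$ is a single photon in one of $D$ output modes.*

The circuit uses one step of single-photon catalysis [13] for each pair $(i,j)$, on a beam splitter of reflectivity $1/(2D)$. Each step fails with probability $O(1/D)$, so all $D$ steps succeed together with constant probability. Each step also gives a two-photon nonlinearity of size $\Theta(1/D^2)$. A final detector selects the events in which this nonlinearity has acted, and a linear network removes all cross terms exactly (see **Appendix A**). Run backwards, the same circuit splits one photon into two.

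***Arbitrary multi-qubit gates*** - We join the $n$ qubits pairwise along a balanced binary tree, until one photon in $2^n$ modes carries the whole state. On that photon any unitary is a deterministic interferometer [1,14]. We then split the photon along the same tree. The dimensions on one level multiply to at most $2^n$, so Eq. (3) costs a factor $2^{-O(n)}$ per level. There are only $\lceil\log_2n\rceil$ levels.

**Theorem 1.** *For every $n\ge2$ and every $n$-qubit unitary $U$, there is an explicit heralded circuit with $k=2^{n+1}+O(n2^{n/2})$ ancilla photons such that $\bar U=\sqrt p\,U$ and*

$$p\ge2^{-8n\lceil\log_2n\rceil-34n}. \tag{4}$$

The proof is in **Appendix B**. Only the central interferometer depends on $U$. The circuit is therefore also a universal variational ansatz whose success probability does not change during training.

**Table I** compares it with gate-by-gate synthesis. It beats the heralded decomposition from four qubits onward. From five qubits onward it would still win if every CNOT could be cascaded at the value $0.1524$ of Ref. [5].

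| $n$ | CNOTs needed (at least) | $-\log_2p$ at $2/27$ per CNOT | $-\log_2p$ at $0.1524$ per CNOT | $-\log_2p$, this work | $k$, this work |
|---|---|---|---|---|---|
| 3 | 14 | 53 | 38 | 109 | 32 |
| 4 | 61 | 229 | 166 | 166 | 59 |
| 5 | 252 | 946 | 684 | 231 | 110 |
| 6 | 1020 | 3830 | 2768 | 296 | 193 |
| 8 | 16378 | 61498 | 44451 | 426 | 631 |

*Table I. Cost of a generic $n$-qubit unitary, rounded to integers. The last two columns follow from Eq. (B1).*

One might hope that training $W$ would find a much better design. The next result rules this out.

**Theorem 2.** *(a) The unitaries that can be implemented exactly with $k<2^n-2n$ have Haar measure zero.*

*(b) There is a constant $c>0$ such that, for all sufficiently large $n$, the following holds for every $U$ outside a set of Haar measure at most $e^{-c4^n}$. Every circuit with $F\ge1/2$, with any number of ancilla photons and whether heralded or not, satisfies*

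$$p\le2^{-\frac14n\log_2n}. \tag{5}$$

The difficulty in (b) is that $k$ is unbounded, so the entries of $W$ cannot simply be counted. We first show that a circuit with large $p$ must couple weakly to most of its ancillas. This follows from an inequality with no dependence on the matrix size (see **Appendix C**).

**Lemma 2.** *Every complex square matrix $A$ with $\|A\|\le1$ satisfies*

$$|\operatorname{per}A|\le\exp\Big[-\frac1{18}\sum_j\big(1-\max_i|A_{ji}|\big)\Big]. \tag{6}$$

Berkowitz and Devlin conjectured this bound, up to the constant and a polynomial prefactor (Conjecture 1 of Ref. [15]).

We then expand $\bar U$ in the nonlinear contributions of the weakly coupled ancillas. A term that uses many ancillas at every scale of coupling strength is of size $2^{-\Omega(n\log n)}$. Every other term passes through a bottleneck at some scale. The sum of the bottlenecked terms has far fewer than $4^n$ parameters, so it cannot describe a generic unitary (see **Appendix D**).

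***Deep circuits and stochastic processes*** - For a circuit on many qubits, Theorem 1 can be applied block by block. In a one-dimensional brickwork circuit, a block of width $2m$ holds $m^2$ gates but costs only a factor $2^{-O(m\log m)}$ (see **Appendix E**).

**Corollary.** *Let $m\ge1$. A brickwork circuit of $G$ arbitrary two-qubit gates, with width and depth at least $4m$, has a heralded implementation with $O(4^mG)$ ancilla photons and*

$$p^{1/G}\ge2^{-(128\lceil\log_22m\rceil+544)/m}. \tag{7}$$

The right-hand side tends to one as $m$ grows. For every $\varepsilon>0$, a static chip can thus reach an effective success probability of $1-\varepsilon$ per gate, with a number of ancillas per gate that depends only on $\varepsilon$. That number is enormous, so this is a statement of principle.

The splitting gate also applies to the stochastic simulators considered in Ref. [5]. A model with a $d$-dimensional memory and $L$ symbols applies an isometry $\mathbb C^d\to\mathbb C^d\otimes\mathbb C^L$ at each step. We store the memory in one photon, apply the isometry with an interferometer, and split off the symbol. Conditioned on one photon in the symbol register, the step is exact, and it succeeds with probability above $(190\,d^2L^2)^{-2}$. This is polynomial in the memory dimension. A gate decomposition of a generic isometry needs $\Omega(d^2L)$ two-qubit gates by parameter counting, and its success probability is exponentially small in that number.

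***Conclusion*** - Designing a photonic circuit as one operator raises the success probability of a generic $n$-qubit unitary from $2^{-\Omega(4^n)}$ to $2^{-\Theta(n\log n)}$, and no design in this model achieves a better order in the exponent. The optimal order is reached without numerical search and with nearly the minimum number of photons.

Our construction does not improve the value $0.1524$ for an isolated CNOT, and its absolute rates are far below experimental reach. The coefficient of $n\log_2n$ is located only between $1/4$ and $8$. The upper bound concerns single-photon ancillas and one accepted pattern of single-photon detections, and it does not cover feed-forward or entangled sources.

## Appendix A: The joining and splitting gates

Add vacuum modes $c_g$, one for each $g=(i,j)$, and one further vacuum mode $e$. Order the $D$ labels $g$ arbitrarily. Define

$$\hat v_g=\tfrac12(\hat a_i+\hat b_j+\hat c_g+\hat e),\qquad|\psi_g\rangle=\tfrac1{\sqrt2}(\hat v_g^\dagger)^2|\mathrm{vac}\rangle .$$

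Let $r=1/(2D)$ and $\eta=\sqrt{1-r}$. In step $g$, mode $v_g$ meets an ancilla photon on a beam splitter of reflectivity $r$, and we require one photon at the ancilla output. If $v_g$ holds $N$ photons, the amplitude is

$$f_N=\eta^{N+1}-Nr\eta^{N-1},\qquad f_0=\eta,\quad f_1=1-2r,\quad f_2=\eta(1-3r).$$

In the same step, all modes orthogonal to $v_g$ in the span of $a,b,c,e$ are attenuated by $\tau=(1-2r)/\eta\le1$. A two-photon state with $N$ photons in $v_g$ thus acquires the factor $f_N\tau^{2-N}$. This factor is the same for $N=0$ and $N=1$. On two-photon states, step $g$ is therefore exactly

$$\lambda\big(I-\kappa|\psi_g\rangle\langle\psi_g|\big),\qquad\lambda=\frac{(1-2r)^2}{\eta},\qquad\kappa=\frac{r^2}{(1-2r)^2}=\frac1{4(D-1)^2}. \tag{A1}$$

Take the input $|\xi_0\rangle=\sum_gz_g|a_ib_j\rangle$, and let $\lambda^g|\xi_g\rangle$ be the state after $g$ steps. With $\beta_g=\langle\psi_g|\xi_{g-1}\rangle$, Eq. (A1) gives

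$$|\xi_g\rangle=|\xi_0\rangle-\kappa\sum_{h\le g}\beta_h|\psi_h\rangle .$$

Let $T$ be the strictly lower triangular matrix with $T_{gh}=\langle\psi_g|\psi_h\rangle$ for $h<g$. Since $\langle\psi_g|\xi_0\rangle=z_g/\sqrt8$, we obtain $(I+\kappa T)\beta=z/\sqrt8$.

After step $D$, we require one photon in $e$ and none in $a$ or $b$. We have $\langle c_ge|\psi_h\rangle=\delta_{gh}/\sqrt8$ and $\langle c_ge|\xi_0\rangle=0$. The remaining photon therefore has the amplitude vector

$$-\frac{\lambda^D\kappa}8(I+\kappa T)^{-1}z \tag{A2}$$

on the modes $c$.

Distinct modes $v_g$ and $v_h$ have overlap $1/4$ or $1/2$, and $T_{gh}$ is the square of that overlap. All row and column sums of $T$ are thus at most $(D-1)/4$. Since $D\ge4$,

$$\kappa\|T\|\le\frac1{16(D-1)}\le\frac1{48}.$$

Hence $-\frac{48}{49}(I+\kappa T)$ is a contraction. Applying it to the modes $c$ turns (A2) into $\alpha_Dz$, with

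$$\alpha_D=\frac{48}{49}\,\frac{(1-\frac1D)^{2D-2}(1-\frac1{2D})^{-D/2}}{32D^2}\ge\frac{48}{49}\,\frac{e^{-2}e^{1/4}}{32D^2}>\frac1{190D^2}.$$

This proves Lemma 1.

The splitting gate is the adjoint interferometer, with sources and detectors exchanged. It uses $D+1$ ancilla photons, and its conditional operator is the adjoint of the one above. It therefore maps

$$|c_{ij}\rangle\mapsto\alpha_D|a_ib_j\rangle+(\text{terms with both photons in }a\text{ or both in }b). \tag{A3}$$

On any input, it increases the photon number by exactly one.

## Appendix B: The $n$-qubit circuit

Divide the qubits recursively into two parts of nearly equal size. The resulting tree has $n-1$ internal nodes and depth $\lceil\log_2n\rceil$. A node $u$ with $n_u$ leaves below it has dimension $D_u=2^{n_u}$. The sum $\sum_un_u$ equals the sum of the leaf depths, so it is at most $n\lceil\log_2n\rceil$.

Apply a joining gate at each node from the leaves to the root. Apply $U$ to the $2^n$ modes of the resulting photon, and then apply a splitting gate at each node from the root to the leaves.

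A subtree with $l$ leaves adds exactly $l-1$ photons. Its leaves can each hold one photon only if exactly one photon entered it. The unwanted terms in (A3) therefore never contribute to the dual-rail subspace, and the operator on that subspace is $(\prod_u\alpha_{D_u}^2)\,U$.

Every other output term has $n$ photons in total and so leaves some qubit empty. We remove these terms with a Hong-Ou-Mandel filter, in the spirit of Ref. [16]. Let $\mathsf h$ be the $2\times2$ Hadamard unitary. Send each qubit and two ancilla photons through the orthogonal matrix

$$\frac1{\sqrt3}\begin{bmatrix}\mathsf h&\sqrt2\,I\\\sqrt2\,I&-\mathsf h\end{bmatrix},$$

and require one photon in each ancilla output. An empty qubit passes with amplitude $\operatorname{per}(-\mathsf h/\sqrt3)=0$. A single photon passes from rail $x$ to rail $y$ with amplitude $-\frac2{\sqrt{27}}\mathsf h_{1-x,1-y}$. This is $2/\sqrt{27}$ times a fixed unitary, which we undo.

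The complete circuit is heralded, with

$$p\ge\Big(\frac4{27}\Big)^n\,190^{-4(n-1)}\,2^{-8\sum_un_u},\qquad k=2n+\sum_u(2D_u+1). \tag{B1}$$

Since $\frac{27}4\cdot190^4<2^{34}$, Eq. (4) follows. The root has $D_u=2^n$ and every other node has $D_u\le2^{\lceil n/2\rceil}$, which gives the stated $k$. This proves Theorem 1.

## Appendix C: The permanent inequality

Let $A$ be $N\times N$, and let $z_i=e^{\mathrm i\theta_i}$ be independent uniform phases. We use two published results.

1. The logarithmic Sobolev inequality on the circle [17] tensorizes. For Lipschitz $f(\theta)$ it gives $\mathbb E[f^2\ln f^2]-\mathbb Ef^2\ln\mathbb Ef^2\le2\,\mathbb E|\nabla f|^2$.
2. For $a\in\mathbb C^N$, $\mathbb E|\sum_ia_iz_i|\le\frac{\sqrt\pi}2\|a\|_2+(1-\frac{\sqrt\pi}2)\|a\|_\infty$ [18].

As in Ref. [15], we start from Glynn's identity and use result 2 for the mean. The new ingredient is the concentration step.

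With $y=Az$, expanding the product gives $\operatorname{per}A=\mathbb E\prod_j\bar z_jy_j$. Since $u\le e^{u-1}$,

$$|\operatorname{per}A|\le\mathbb E\,e^{-g/2},\qquad g=2\sum_j(1-|y_j|).$$

Put $B=(I-A^\dagger A)^{1/2}$. Then $g=\sum_j(|y_j|-1)^2+\|Bz\|^2$. Thus $\sqrt g$ is the distance from $(Az,Bz)$ to the set $\{(u,0):|u_j|=1\text{ for all }j\}$. The map $z\mapsto(Az,Bz)$ is an isometry, so $\sqrt g$ is 1-Lipschitz in $\theta$. It follows that $|\nabla g|^2\le4g$ almost everywhere.

We now apply Herbst's argument. Let $\Psi(s)=-\ln\mathbb Ee^{-sg}$. Result 1 with $f=e^{-sg/2}$ gives $\Psi-s\Psi'\le2s^2\Psi'$. This says that $(1+2s)\Psi(s)/s$ is nondecreasing for $s>0$. Its limit at $s=0$ is $\mathbb Eg$. Each row of $A$ has norm at most one, so result 2 gives

$$\Psi(\tfrac12)\ge\frac{\mathbb Eg}4\ge\frac12\Big(1-\frac{\sqrt\pi}2\Big)\sum_j\big(1-\max_i|A_{ji}|\big).$$

The prefactor exceeds $1/18$, which proves Lemma 2.

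## Appendix D: Limits on all circuits

For part (a) of Theorem 2, note that $W\mapsto\bar U$ is a homogeneous polynomial map on $\mathbb C^{(2n+k)^2}$. If $(2n+k)^2<4^n$, its image is a cone on which some nonzero polynomial vanishes. The unitary group is connected and Zariski dense, so the zeros of this polynomial have Haar measure zero.

For part (b), let $n$ be large and let $W$ be any circuit with $p>n^{-n/4}$. We show that $\bar U$ is close to a member of a short list that depends only on $n$. By appending uncoupled ancillas we may assume $k\ge2^n$. By rescaling $W$ slightly we may assume $\|W\|<1$. Neither change affects $F$ or the strict inequality for $p$.

**1. Ordering the ancillas.** Some entry satisfies $|\bar U_{yx}|^2\ge2^{-n}p$. By Lemma 2, the row deficits $1-\max_i|A_{ji}|$ of $A=W[y,x]$ sum to $O(n\ln n)$.

Hence all but $O(n\ln n)$ rows contain an entry of modulus above $3/4$. Such entries lie in distinct columns, because columns have norm at most one. At most $n$ of them lie in signal columns. Relabel the detectors so that those in the ancilla block are diagonal, and adjust the detector phases so that $W_{ii}\ge0$ for every ancilla $i$. This changes $\bar U$ only by a global phase.

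The numbers $w_i=1-W_{ii}$ then sum to $O(n\ln n)$. Sorting the ancillas $i=1,\dots,k$ by decreasing $w_i$ gives

$$\sum_iw_i\le n^2,\qquad w_i\le n^2/i. \tag{D1}$$

**2. A Gaussian representation.** Put $Q=I-W$. Then $Q+Q^\dagger-Q^\dagger Q=I-W^\dagger W>0$, and likewise with $QQ^\dagger$. So row $i$ and column $i$ of $Q$ have norm at most $\sqrt{2w_i}$, and the Hermitian part of $Q^{-1}$ exceeds $I/2$. Define the convergent integral

$$\langle f\rangle_Q=\frac1{\pi^{2n+k}\det Q}\int_{\mathbb C^{2n+k}}f\,e^{-\phi^\dagger Q^{-1}\phi}\,d\phi .$$

Wick's formula states that $\langle\prod_l\phi_{i_l}\bar\phi_{j_l}\rangle_Q=\operatorname{per}(Q_{i_lj_{l'}})$. Let $t_i=|\phi_i|^2$, and let $x_q$ and $y_q$ be the modes occupied by qubit $q$. Equation (1) becomes

$$\bar U_{yx}=\Big\langle E_{yx}\prod_{i=1}^k(1-t_i)\Big\rangle_Q,\qquad E_{yx}=\prod_{q=1}^n\big(\delta_{y_qx_q}-\phi_{y_q}\bar\phi_{x_q}\big). \tag{D2}$$

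For a diagonal matrix $0\le S\le I$,

$$\langle f\,e^{-\phi^\dagger S\phi}\rangle_Q=Z_S\langle f\rangle_{Q_S},\qquad Q_S=(Q^{-1}+S)^{-1}=Q-QRQ. \tag{D3}$$

Here $X=I+S^{1/2}QS^{1/2}$, $Z_S=1/\det X$ and $R=S^{1/2}X^{-1}S^{1/2}$. The Hermitian part of $X$ is at least $I$, so $|Z_S|\le1$ and $\|R\|\le1$. The Hermitian part of $Q_S^{-1}$ exceeds $I/2$, so $I-Q_S$ is again a contraction.

Since $\|Q\|\le2$, row $i$ and column $i$ of $Q_S$ have norm at most $3\sqrt{2w_i}$. For ancillas $i,j$ we also have $|(Q_S)_{ij}|\le|Q_{ij}|+2\sqrt{w_iw_j}$.

**3. A bound on insertions.** Define $H_{ij}=|Q_{ij}|+20\sqrt{w_iw_j}$. For a multi-index $\nu$ on the ancillas, write $t^\nu=\prod_it_i^{\nu_i}$ and $|\nu|=\sum_i\nu_i$. Let $H[\nu]$ repeat row and column $i$ of $H$ exactly $\nu_i$ times. We claim that, for any set $P$ of ancillas on which $\nu$ vanishes,

$$\Big|\Big\langle E_{yx}\,t^\nu e^{-\phi^\dagger S\phi}\prod_{i\in P}(1-t_i)\Big\rangle_Q\Big|\le\operatorname{per}H[\nu]. \tag{D4}$$

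By (D3) and Wick's formula, the average is $Z_S$ times the permanent of a bordered matrix. Its main block $A$ is a submatrix of $I-Q_S$. Its border has $\nu_i$ rows and $\nu_i$ columns for each $i$, with entries from $-Q_S$. Call the corner block $C$.

Expand the permanent according to which entries of $C$ are used. If border rows $v_1,\dots,v_r$ and border columns $u_1,\dots,u_r$ remain, the cofactor is

$$\sum_{|I|=|J|=r}\operatorname{per}u[I]\;\operatorname{per}A[I^c,J^c]\;\operatorname{per}v[J].$$

The middle factors form the compression of a tensor power of $A$ to orthonormal symmetric tensors, which has norm at most one. Cauchy-Schwarz gives $\sum_I|\operatorname{per}u[I]|^2\le r!\prod_l\|u_l\|^2$, and likewise for $v$. The cofactor is therefore at most $r!\prod_l\|u_l\|\|v_l\|$ in modulus.

This last quantity is the permanent of the rank-one matrix $(\|v_l\|\|u_{l'}\|)$. Summing the expansion again bounds the full permanent by that of the matrix with entries $|C_{ij}|+18\sqrt{w_iw_j}\le H_{ij}$. This proves (D4).

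**4. A truncated expansion.** Call ancilla $i$ *weak* if $i>N_0=n^{100}$. Call $\nu$ *admissible* if it is supported on weak ancillas and no $\nu_i$ equals one. Define a cost and a budget by

$$\chi(\nu)=\sum_i\nu_i\ell_i,\qquad\ell_i=\lceil\log_2i\rceil,\qquad\Lambda=\lfloor0.92\,n\ln n\rfloor .$$

Taylor's formula for $(1-t)e^t$ gives, for every $M\ge1$,

$$1-t=e^{-t}\sum_{j<M}c_jt^j+\int_0^1\frac{s^{M-1}}{(M-1)!}\Big[(1-M)t^M-(1-s)t^{M+1}\Big]e^{-st}ds, \tag{D5}$$

where $c_j=(1-j)/j!$. The power $t^1$ never occurs. In the integral, each of the two powers carries total absolute weight at most one.

Apply (D5) to the weak factors of (D2) in increasing order of $i$. At ancilla $i$, choose the least $M$ for which the cost accumulated so far, plus $M\ell_i$, exceeds $\Lambda$. Continue expanding in the terms of the finite sum. Stop in the integral term, leaving all later factors as they are. The result is

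$$\bar U_{yx}=K_{yx}+\mathcal R_{yx},\qquad K_{yx}=Z'\sum_{\chi(\nu)\le\Lambda}c_\nu\Big\langle E_{yx}\,t^\nu\prod_{i\le N_0}(1-t_i)\Big\rangle_{Q'}. \tag{D6}$$

The sum is over admissible $\nu$, and $c_\nu=\prod_ic_{\nu_i}$. The quantities $Z'$ and $Q'$ are those of (D3) with $S$ the projector on the weak ancillas.

Each stopped term has an admissible $\nu$ with $\chi(\nu)>\Lambda$ and $|\nu|\le\Lambda+2$. Each such $\nu$ arises at most once, since its last nonzero entry marks the stopping point. Put $\tilde H_{ij}=2^{(\ell_i+\ell_j)/10}H_{ij}$. Then (D4) gives

$$|\mathcal R_{yx}|\le2^{-\Lambda/5}\sum_{J=2}^{\Lambda+2}\ \sum_{\substack{\nu\text{ admissible}\\|\nu|=J}}\operatorname{per}\tilde H[\nu]. \tag{D7}$$

By (D1), row $i$ and column $i$ of $H$ have norm at most $21n^2/\sqrt i$, and $H_{ii}\le21n^2/i$. Also $\tilde H_{ij}\le(2\max(i,j))^{1/5}H_{ij}$. Summing over weak indices,

$$\sum_{i,j}\tilde H_{ij}^4\le2\sum_{i>N_0}(2i)^{4/5}\frac{(21n^2)^4}{i^2}=O(n^{-12}),\qquad\sum_i\tilde H_{ii}^2=O(n^{-56}).$$

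So the entrywise $\ell^4$ norm of $\tilde H$ and the $\ell^2$ norm of its diagonal are both at most some $h=O(n^{-3})$.

Fix the ordered list of nonzero entries of $\nu$, for which there are at most $2^J$ choices. Fix also one of the $J!$ permutations in the permanent. These data define a directed multigraph with $J$ edges. Every vertex has at least four edge ends, because nonzero entries of $\nu$ are at least two. We must sum the product of $\tilde H$ over the edges, over labelings of the vertices by weak ancillas.

Allow all labelings, and sum over one vertex at a time by Hölder's inequality. Use exponent 4 for ordinary edges and exponent 2 for loops. The reciprocal exponents at each vertex add up to at least one, which suffices for counting measure. Each step replaces the incident factors by their partial norms, so the sum is at most $h^J$.

The inner sum in (D7) is thus at most $(2Jh)^J\le2^{-J}$. Since $0.92\ln2/5>0.1275$,

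$$|\mathcal R_{yx}|\le2^{-\Lambda/5}\le n^{-0.127n}. \tag{D8}$$

**5. The bottleneck.** Let $j_b(\nu)=\sum_{i>2^b}\nu_i$, so that $\sum_{b\ge0}j_b(\nu)=\chi(\nu)$. Every $\nu$ in (D6) has an integer $b$ with

$$\log_2N_0\le b\le0.95n,\qquad(b+1)\,j_b(\nu)\le0.95n. \tag{D9}$$

Otherwise, summing $0.95n/(b+1)$ over this range would give $\chi(\nu)\ge0.95n(\ln n-O(\ln\ln n))>\Lambda$.

Choose the least such $b$. Write $\nu=\nu'+\nu''$, with $\nu'$ supported on $i\le2^b$ and $\nu''$ on $i>2^b$. Group the terms of $K$ by the triple $\sigma=(b,j,\chi'')$, where $j=|\nu''|$ and $\chi''=\chi(\nu'')$. There are $\mathrm{poly}(n)$ triples.

We have $\chi(\nu)=\chi(\nu')+\chi''$, and $j_{b'}(\nu)=j_{b'}(\nu')+j$ for $b'\le b$. Within a group, $\nu'$ and $\nu''$ therefore range independently, and the range of $\nu'$ depends only on $n$ and $\sigma$. Hence

$$K_{yx}=Z'\sum_\sigma\langle f^{yx}_\sigma g_\sigma\rangle_{Q'}.$$

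Here $f_\sigma^{yx}$ is a polynomial that does not depend on $W$ or $k$. It involves only the signal modes and the first $2^b$ ancillas, which we call the *low* modes. The polynomial $g_\sigma=\sum c_{\nu''}t^{\nu''}$ does not depend on $x$ or $y$, and has degree $j$ in each of $\phi$ and $\bar\phi$.

Sort the Wick pairings by the factors of $f$ that are paired with factors of $g$. This gives

$$Z'\langle f_\sigma^{yx}g_\sigma\rangle_{Q'}=\sum_{r=0}^j\frac1{r!^2}\sum_{\alpha,\beta}\Big\langle\prod_{l=1}^r\frac{\partial}{\partial\phi_{\alpha_l}}\frac{\partial}{\partial\bar\phi_{\beta_l}}f_\sigma^{yx}\Big\rangle_{Q'}\Theta^\sigma_{\alpha\beta},$$

where $\alpha$ and $\beta$ are $r$-tuples of low modes and

$$\Theta^\sigma_{\alpha\beta}=Z'\Big\langle\prod_{l=1}^r\Big(\sum_iQ'_{\alpha_li}\frac\partial{\partial\bar\phi_i}\Big)\Big(\sum_iQ'_{i\beta_l}\frac\partial{\partial\phi_i}\Big)g_\sigma\Big\rangle_{Q'}.$$

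There are at most $2^{b+1}$ low modes. By (D9), each $\sigma$ contributes at most $(j+1)4^{0.95n}$ numbers $\Theta$. The factor multiplying each $\Theta$ is a fixed polynomial in the low-mode entries of $Q'$, and there are $O(4^{0.95n})$ such entries in total. Thus $K$ is the value of one polynomial map, depending only on $n$, at a point with $\mathrm{poly}(n)\,4^{0.95n}$ complex coordinates.

**6. Counting.** Every $\nu$ in (D6) has $|\nu|\le\Lambda$ and is supported on $i\le2^\Lambda$, so there are at most $(2^\Lambda+1)^\Lambda$ of them. The polynomials $f^{yx}_\sigma$ and $g_\sigma$ therefore have degree $\mathrm{poly}(n)$, and the moduli of their coefficients sum to at most $2^{\mathrm{poly}(n)}$. By Wick's formula, the same bounds hold for the polynomial map of step 5. The entries of $Q'$ have modulus at most 2, so also $|\Theta|\le2^{\mathrm{poly}(n)}$.

Rounding all coordinates to a grid of spacing $2^{-\mathrm{poly}(n)}$ then changes each entry of $K$ by at most $n^{-n}$. Together with (D8), this gives a list of at most $\exp(\mathrm{poly}(n)\,4^{0.95n})$ matrices, depending only on $n$, that contains a matrix $Y$ with

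$$\|\bar U-Y\|_F\le2^{n+1}n^{-0.127n}=o(\|\bar U\|_F).$$

The last step uses $\|\bar U\|_F>n^{-n/8}$. In particular $Y\ne0$. If $F\ge1/2$, it follows that

$$|\operatorname{Tr}U^\dagger Y|\ge\tfrac12\,2^{n/2}\|Y\|_F. \tag{D10}$$

On the unitary group $\mathrm U(d)$, a real function that is 1-Lipschitz in Frobenius norm deviates from its Haar mean by at least $t$ with probability at most $2e^{-c_0dt^2}$, where $c_0>0$ is absolute [19]. The real and imaginary parts of $\operatorname{Tr}(U^\dagger Y)/\|Y\|_F$ are such functions, with mean zero. For fixed $Y$, (D10) therefore has probability at most $4e^{-c_04^n/8}$. A union bound over the list proves Theorem 2(b).

## Appendix E: Brickwork circuits

Let the circuit have $n\ge4m$ qubits and $\Delta\ge4m$ layers. In layer $s$, a gate acts on qubits $q$ and $q+1$ whenever $q\equiv s\pmod2$. Thus $G\ge n\Delta/4$.

Give each gate the integer coordinates $(s+q)/2$ and $(s-q)/2$. Neither coordinate decreases from a gate to a later gate that shares a qubit with it. We may therefore tile this coordinate plane by $m\times m$ squares and execute the tiles in lexicographic order.

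A tile has $m^2$ gate positions and spans $2m-1$ values of each of $q$ and $s$. Its gates act on at most $2m$ qubits. All tiles that meet the circuit lie in a $2n\times2\Delta$ rectangle of the $(q,s)$ plane, which has $2n\Delta$ gate positions. There are hence at most $2n\Delta/m^2\le8G/m^2$ such tiles.

By Theorem 1, each tile is heralded, uses $O(4^m)$ ancilla photons, and succeeds with probability at least $2^{-2m(8\lceil\log_22m\rceil+34)}$. Multiplying over the tiles gives Eq. (7).
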